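\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Null}{\operatorname{Null}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{assumptions}[thm]{Assumptions}
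\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The null locus of a subvariety with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C25, 14F10, 14F17, 32F10}

\begin{abstract}
Let $Y$ be a codimension $q$ submanifold with ample normal bundle in a complex
projective manifold. We prove that the subvarieties of dimension at least $q$
that do not meet $Y$ form a Zariski closed set, and we deduce from the same
argument a connectedness theorem of Fulton--Hansen type for $Y$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Subvarieties of projective spaces have two basic intersection properties.
Let $Y\subset\p^n$ be a subvariety of codimension $q$, and $f:Z\to\p^n$ a
morphism from a projective variety. Then
\begin{itemize}
\item $f^{-1}(Y)$ is nonempty if $\dim f(Z)\ge q$, and
\item $f^{-1}(Y)$ is connected if $\dim f(Z)>q$ (\cite{FH79}).
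\end{itemize}
It has been asked since \cite{Har70} and \cite{FH79} how much of this remains
true for a submanifold $Y$ with ample normal bundle in an arbitrary projective
manifold $X$. Neither property holds literally. The first one is destroyed by
blowing up a point outside $Y$. The second one fails in an example of
Hartshorne, where the preimage of $Y$ in a finite cover of $X$ is disconnected
(see \cite[Chapter V]{Har70}).

In this paper we show that both failures are of a finite nature. The first one is
recorded by the following set.

\begin{defn}
Let $X$ be a projective variety, $Y\subset X$ a closed subset, and $q\ge1$ an
integer. Unless it is specified otherwise, $q$ is the codimension of $Y$.
A closed subvariety $Z\subset X$ is \emph{null} if $\dim Z\ge q$ and
$Z\cap Y=\emptyset$. The \emph{null locus} $\Null(Y)$ is the union of all null
subvarieties.
\end{defn}

The next theorem collects the earlier results on the null locus that are closest
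to ours.

\begin{thm}\label{thm:known}
Let $X$ be a complex projective manifold, and $Y\subset X$ a positive dimensional
submanifold of codimension $q$ with ample normal bundle.
\begin{enumerate}
\item If $q=1$, then $\Null(Y)$ is the exceptional locus of a birational morphism
\textup{(\cite[III.4.2]{Har70})}.
\item Null subvarieties do not move in families covering $X$
\textup{(\cite{FL82}; see also \cite{Pet09})}. Thus $\Null(Y)$ lies in a
countable union of proper closed subsets.
\item Only finitely many prime divisors are null \textup{(\cite{Ott16})}.
\item If the normal bundle is Griffiths positive, then $X\setminus Y$ is
$q$-convex \textup{(\cite{Sch73})}. Thus, by the maximum principle, $\Null(Y)$
lies in a compact subset of $X\setminus Y$.
\end{enumerate}
\end{thm}

A conjecture that goes back to Hartshorne and Schneider predicted that ampleness
is enough in (4). It was recently disproved by Liu and Wan, already for $q=2$
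(\cite{LW26}). This leaves open the geometric conclusion that one wanted to draw
from it. Can null subvarieties accumulate on $Y$? Can they be Zariski dense in
$X$? Theorem~\ref{thm:known} answers these questions when $Y$ is a divisor or a
curve, but not for a surface in a fourfold.

Our main result answers both questions in the negative, in all dimensions and
codimensions. We allow singularities and excess intersection.

\begin{assumptions}\label{assumptions}
Let $X$ be a complex projective variety, and $Y\subset X$ a closed subscheme with
ideal sheaf $\sI$. We assume that there is an ample vector bundle $\sN$ of rank
$q\ge1$ on $Y$, together with a surjection
$\sN^*\twoheadrightarrow\sI/\sI^2$. Null subvarieties are defined using this
integer $q$.
\end{assumptions}

These assumptions hold when $Y$ is a local complete intersection of codimension
$q$ with ample normal bundle. They also hold when $Y$ is the zero scheme of a
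section of a rank $q$ vector bundle whose restriction to $Y$ is ample.

\begin{thm}\label{main_thm_null}
Under Assumptions~\ref{assumptions}, $\Null(Y)$ is Zariski closed in $X$. In
other words, there are finitely many subvarieties of $X$, all disjoint from $Y$,
such that every subvariety of dimension at least $q$ disjoint from $Y$ is
contained in one of them.
\end{thm}

In numerical terms, the class of $Y$ is strictly positive away from a closed set,
as is the class of a nef and big divisor.

\begin{cor}\label{cor:numerical}
Let $X$ be a complex projective variety, $H$ an ample divisor on $X$, and
$Y\subset X$ a nonempty local complete intersection of codimension $q\ge1$ with
ample normal bundle. There is a closed subset $\Sigma\subset X$ disjoint from $Y$
such that, for every subvariety $Z$ of dimension $z\ge q$,
$$
Y\cdot Z\cdot H^{z-q}>0\quad\Longleftrightarrow\quad Z\not\subset\Sigma .
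$$
\end{cor}

Next we turn to connectedness. Suppose that $X$ is smooth, and that $Y$ is a
connected positive dimensional local complete intersection with ample normal
bundle. Let $K(\hat X)$ be the field of formal rational functions along $Y$. By
\cite[Theorem 6.7]{Har68}, the degree
$$
\delta(Y):=\big[K(\hat X):K(X)\big]
$$
is finite. One says that $Y$ is \emph{G3} if $\delta(Y)=1$.

\begin{thm}\label{main_thm_connected}
Let $X$ and $Y$ be as in Assumptions~\ref{assumptions}. Consider all morphisms
$f:Z\to X$, where $Z$ is a projective variety and $\dim f(Z)>q$.
\begin{enumerate}
\item The number of connected components of $f^{-1}(Y)$ is bounded independently
of $Z$ and $f$.
\item Suppose that $X$ is smooth, and that $Y$ is a connected positive
dimensional local complete intersection with normal bundle $\sN$. There is a
closed subset $T\subsetneq X$ such that, whenever $f(Z)\not\subset T$, the set
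$f^{-1}(Y)$ is nonempty and has at most $\delta(Y)$ connected components. In
particular it is connected if $Y$ is G3.
\end{enumerate}
\end{thm}

\begin{rem} \
\begin{itemize}
\item B\u{a}descu and Schneider proved that $Y$ as in (2) is G3 if and only if
$f^{-1}(Y)$ is connected for every \emph{surjective} $f$ (\cite{BS02}). So the
G3 condition is necessary and sufficient for the Fulton--Hansen connectedness
property to hold outside a proper closed subset of $X$.
\item Our proofs use characteristic zero, and we do not give effective bounds for
the degrees of $\Null(Y)$ and $T$.
\end{itemize}
\end{rem}

Here is the plan of the paper.

Section~\ref{section:preliminaries} recalls what we need about graded modules,
top degree cohomology, and modules over the Weyl algebra.

In Section~\ref{section:moderate} we study quasi-projective varieties $U$ such
that $h^j(U,\sO_U(-a))$ grows at most like $a^{\dim U}$ for $j\ge q$. The duals
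of these cohomology groups form modules over the homogeneous coordinate ring.
These modules need not be finitely generated. However, vector fields act on them,
and the growth condition forces them to be holonomic, hence free on a dense open
set (Proposition~\ref{prop:generic_freeness}). This determines the cohomology of
every subvariety that meets this open set, up to torsion
(Proposition~\ref{prop:restriction}). The idea of replacing finite generation of
cohomology modules by holonomicity is due to Lyubeznik, in the setting of local
cohomology of regular rings (\cite{Lyu93}).

In Section~\ref{section:ample} we verify the growth condition for the complement
of $Y$ in any subvariety of $X$, and prove the results stated above.

\

\noindent{\bf Notation and conventions.}
The ground field is $\C$. A variety is an integral separated scheme of finite
type. Subvarieties are closed unless we say otherwise. For a vector bundle $\sF$
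on a scheme $Y$, we set $\p_Y(\sF)=\operatorname{Proj}_Y(\Sym\sF)$.

If $\fp$ is a prime ideal in a ring $S$, with residue field $\kappa(\fp)$, and
$M$ is an $S/\fp$-module, then we write
$\rank_{S/\fp}M=\dim_{\kappa(\fp)}M_\fp$. We do not require $M$ to be finitely
generated.

\section{Preliminaries}\label{section:preliminaries}

\subsection{Cohomology modules}

\begin{say}[Graded duals]\label{graded_duals}
Let $S$ be a graded $\C$-algebra, and $N=\bigoplus_{a\in\mathbb Z}N_a$ a graded
$S$-module. Its \emph{graded dual} $N^\vee$ is given by
$(N^\vee)_a=\Hom_\C(N_{-a},\C)$, with $S$ acting by transposition. The functor
$N\mapsto N^\vee$ is exact. If $G$ is a graded free $S$-module of finite rank,
then $(G\otimes_SN)^\vee=\Hom_S(G,N^\vee)$.
\end{say}

\begin{say}[The modules $M^j(F)$]\label{modules}
Let $U\subset\p^N$ be a locally closed subvariety of dimension $m$, and $V$ its
closure. The homogeneous coordinate ring $S$ of $V$ is a domain of dimension
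$m+1$. Cover $U$ by finitely many open subsets $\{u_i\neq0\}$ of $V$ contained in
$U$, where the $u_i\in S$ are nonzero and homogeneous of positive degree. Let
$C^\bullet$ be the \v{C}ech complex with terms
$$
C^j=\bigoplus_{i_0<\dots<i_j}S_{u_{i_0}\cdots u_{i_j}}.
$$
It is a bounded complex of flat graded $S$-modules. For a finitely generated
graded $S$-module $F$, with associated sheaf $\tilde F$ on $V$, we have
$H^j(C^\bullet\otimes_SF)=\bigoplus_aH^j\big(U,\tilde F(a)\big)$. We set
$$
M^j(F):=H^j(C^\bullet\otimes_SF)^\vee\quad\text{and}\quad M^j:=M^j(S).
$$
Thus the degree $a$ part of $M^j$ is the dual of $H^j\big(U,\sO_U(-a)\big)$.
\end{say}

\begin{say}[Top degree cohomology]\label{top}
We will use two facts.
\begin{enumerate}
\item If $U$ is a quasi-projective variety of dimension $m$ that is not complete,
then $H^m(U,\sF)=0$ for every coherent sheaf $\sF$. This is Lichtenbaum's theorem
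(see \cite{Kle67}).
\item Let $Z$ be a projective variety of dimension $z$, and $f:Z\to\p^N$ a finite
morphism, of degree $r$ onto its image. Set $\sO_Z(1)=f^*\sO_{\p^N}(1)$. The
dualizing sheaf $\omega_Z$ has generic rank one, and by \cite[III.7]{Har77}
$$
\Omega_Z:=\Big(\bigoplus_aH^z\big(Z,\sO_Z(a)\big)\Big)^\vee
=\bigoplus_aH^0\big(Z,\omega_Z(a)\big).
$$
So $\Omega_Z$ has rank $r$ over the homogeneous coordinate ring of $f(Z)$.
\end{enumerate}
\end{say}

\subsection{Holonomic modules}

Let $A_k=\C\langle x_1,\dots,x_k,\partial_1,\dots,\partial_k\rangle$ be the Weyl
algebra. We regard the zero module as holonomic.

\begin{thm}[{\cite{Ber72}; see \cite[Chapter 1, \S5]{Bjo79}}]\label{thm:bernstein}
Let $M$ be a left $A_k$-module, not assumed to be finitely generated. Suppose that
$M$ is the union of an increasing sequence of finite dimensional subspaces
$\Gamma_t$ such that
$$
x_i\Gamma_t\subset\Gamma_{t+1},\qquad\partial_i\Gamma_t\subset\Gamma_{t+1},
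\qquad\text{and}\qquad\dim\Gamma_t=O(t^k).
$$
Then $M$ is finitely generated and holonomic.
\end{thm}

\begin{prop}[{\cite[Proposition 3.1.6]{HTT08}}]\label{prop:generic_coherence}
Let $M$ be a holonomic $A_k$-module. There is a nonzero polynomial
$h\in\C[x_1,\dots,x_k]$ such that $M_h$ is finitely generated over
$\C[x_1,\dots,x_k]_h$.
\end{prop}

\section{Varieties with cohomology of moderate growth}\label{section:moderate}

\begin{defn}
Let $U\subset\p^N$ be a locally closed subvariety of dimension $m$, and $q\ge1$
an integer. We say that $U$ is \emph{$q$-moderate} if there is a constant $c$
such that
$$
h^j\big(U,\sO_U(-a)\big)\le c\,a^m\qquad\text{for all }j\ge q\text{ and }a\ge1.
$$
\end{defn}

In this section $U$ is a $q$-moderate variety, and we keep the notation of
\ref{modules}.

\subsection{Generic freeness}

\begin{prop}\label{prop:generic_freeness}
There is a nonzero element $h\in S$ such that $S_h$ is regular and, for every
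$j\ge q$, $M^j_h$ is a free $S_h$-module of finite rank.
\end{prop}

\begin{proof}
Since $M^j=0$ for $j>m$, it is enough to treat one module $M:=M^j$ with $j\ge q$.

\medskip

\noindent{\bf Step 1:} We construct derivations of $S$.

Choose linear forms $x_0,\dots,x_m$ such that $S$ is finite over the polynomial
ring $R:=\C[x_0,\dots,x_m]$. Each $\partial_i=\partial/\partial x_i$ extends
uniquely to a derivation of the fraction field of $S$, and these extensions
commute. If $s\in S$ is homogeneous, with minimal polynomial $\phi\in R[\tau]$,
then $\partial_i s=-(\partial_i\phi)(s)/\phi'(s)$. This is a quotient of
homogeneous elements, of degree $\deg(s)-1$. Every nonzero homogeneous element of
$S$ divides a nonzero homogeneous element of $R$. Applying this to finitely many
generators of $S$, we find a nonzero homogeneous $g\in R$ of degree $e\ge1$ such
that each
$$
\theta_i:=g\,\partial_i
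$$
is a derivation of $S$, homogeneous of degree $e-1$. Setting
$g_i:=\partial_ig\in R$, we have
\begin{equation}\label{eq:bracket}
[\theta_i,\theta_l]=g_i\theta_l-g_l\theta_i .
\end{equation}

\medskip

\noindent{\bf Step 2:} We make $M_g$ into an $A_{m+1}$-module.

The derivations $\theta_i$ extend to all localizations of $S$. So they act on the
complex $C^\bullet$, and hence on $H^j(C^\bullet)$. This action satisfies the
Leibniz rule and \eqref{eq:bracket}. Let $\nabla_i:M\to M$ be the negative of the
transpose of $\theta_i$. It raises degrees by $e-1$. In what follows, an element
of $S$ also stands for the corresponding multiplication operator, and products
of operators are compositions. Transposition gives
\begin{equation}\label{eq:nabla}
[\nabla_i,s]=\theta_i(s)\quad\text{for }s\in S,\qquad\text{and}\qquad
[\nabla_i,\nabla_l]=\nabla_l\,g_i-\nabla_i\,g_l .
\end{equation}
By the first identity, $\nabla_i$ extends to $M_g$ through the formula
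$$
\nabla_i(g^{-t}\mu)=g^{-t}(\nabla_i\mu-t\,g_i\mu),
$$
and the first identity remains valid on $M_g$. So does the second one. Indeed,
the difference of its two sides is $S$-linear by \eqref{eq:bracket}, and it
vanishes on the image of $M$.

Set $D_i:=\nabla_i\,g^{-1}$, acting on $M_g$. Then $[D_i,s]=\partial_i s$ for
$s\in S$. In particular $[D_i,x_l]$ is $1$ if $i=l$, and $0$ otherwise. Moreover,
$$
\nabla_i\nabla_l=D_i\,g\,D_l\,g=D_i(D_l\,g-g_l)g=D_iD_l\,g^2-\nabla_i\,g_l .
$$
Comparing with \eqref{eq:nabla}, we get $[D_i,D_l]\,g^2=0$, and hence
$[D_i,D_l]=0$. So the operators $x_i$ and $D_i$ define a structure of left
$A_{m+1}$-module on $M_g$.

\medskip

\noindent{\bf Step 3:} We show that $M_g$ is holonomic.

For $t\ge0$, let $\Gamma_t\subset M_g$ be the span of the elements $g^{-t}\mu$,
where $\mu\in M$ is homogeneous and $1\le\deg(\mu)\le2et$. The identities
$$
g^{-t}\mu=g^{-t-1}(g\mu),\qquad x_ig^{-t}\mu=g^{-t-1}(x_ig\mu),\qquad
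D_i(g^{-t}\mu)=g^{-t-1}\big(\nabla_i\mu-(t+1)g_i\mu\big)
$$
raise the degree of the numerator by $e$, $e+1$ and $e-1$, respectively. These
numbers lie between $0$ and $2e$. Hence $\Gamma_t$, $x_i\Gamma_t$ and
$D_i\Gamma_t$ are contained in $\Gamma_{t+1}$. If $\mu$ is homogeneous of
arbitrary degree, then $g^{-t}\mu=g^{-t-l}(g^l\mu)$ belongs to $\Gamma_{t+l}$ for
$l\gg0$. So the $\Gamma_t$ exhaust $M_g$. Finally, since $U$ is $q$-moderate,
$$
\dim\Gamma_t\ \le\ \sum_{a=1}^{2et}h^j\big(U,\sO_U(-a)\big)\ =\ O(t^{m+1}).
$$
By Theorem~\ref{thm:bernstein}, $M_g$ is holonomic.

\medskip

By Proposition~\ref{prop:generic_coherence}, there is a nonzero $g'\in R$ such
that $M_{gg'}$ is finitely generated over $R_{g'}$, and hence over $S_{gg'}$. A
finitely generated module over a noetherian domain becomes free after inverting
one nonzero element. The regular locus of $\operatorname{Spec}S$ is open and
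dense. The proposition follows.
\end{proof}

\begin{say}[The set $T$ and the ranks $\rho_j$]\label{T}
Let $h$ be as in Proposition~\ref{prop:generic_freeness}. For $j\ge q$, denote by
$\rho_j$ the rank of $M^j_h$. Pick a nonzero homogeneous component $h_0$ of $h$,
and set
$$
T:=(V\setminus U)\cup\{h_0=0\}\subsetneq V .
$$
If $\fp\subset S$ is the homogeneous ideal of a subvariety not contained in $T$,
then $h_0\notin\fp$, and therefore $h\notin\fp$. So $S_\fp$ is regular, and
$M^j_\fp\cong S_\fp^{\oplus\rho_j}$ for all $j\ge q$.
\end{say}

\subsection{Restriction to subvarieties}

\begin{prop}\label{prop:restriction}
Let $\fp\subset S$ be the homogeneous ideal of a $z$-dimensional subvariety of
$V$ that is not contained in $T$. Let $F$ be a finitely generated graded
$S/\fp$-module of rank $r$. Then
$$
\rank_{S/\fp}M^j(F)=r\,\rho_{j+m-z}\qquad\text{for every }j\ge q .
$$
\end{prop}

\begin{proof}
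Let $G_\bullet\to F$ be a resolution by graded free $S$-modules of finite rank.
Consider the double complex
$$
K^{i,-l}:=(G_i\otimes_SC^l)^\vee=\Hom_S\big(G_i,(C^l)^\vee\big).
$$
Only finitely many values of $l$ occur, so both of its spectral sequences
converge. Since the $C^l$ are flat, the total complex has cohomology $M^j(F)$ in
degree $-j$. Taking cohomology first with respect to $l$, we obtain a spectral
sequence
$$
E_2^{i,-l}=\Ext^i_S(F,M^l)\ \Longrightarrow\ M^{l-i}(F).
$$

We localize it at $\fp$. The ring $S_\fp$ is regular of dimension $m-z$, and
$F_\fp\cong\kappa(\fp)^{\oplus r}$. Since $F$ is finitely generated,
$\Ext_S^i(F,-)$ commutes with localization. So, by \ref{T}, for $l\ge q$ we have
\begin{equation}\label{eq:ext}
(E_2^{i,-l})_\fp\cong
\begin{cases}
\kappa(\fp)^{\oplus r\rho_l}&\text{if }i=m-z,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Fix $j\ge q$. All terms of total degree $-j$ have $l=j+i\ge q$. Hence the only
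one that can be nonzero is the term with $i=m-z$ and $l=j+m-z$. A differential
leaving this term has target with $i>m-z$ and $l=j+i-1\ge q$. A differential
entering it has source with $0\le i<m-z$ and $l=j+i+1\ge q$. All these
differentials vanish by \eqref{eq:ext}, and the formula follows.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $U$ be a $q$-moderate variety of dimension $m$ with closure $V$, and suppose
that $B:=V\setminus U$ is nonempty. Let $f:Z\to V$ be a morphism from a
projective variety such that $f(Z)\not\subset T$.
\begin{enumerate}
\item If $\dim f(Z)\ge q$, then $f^{-1}(B)\neq\emptyset$.
\item If $\dim f(Z)>q$, then $f^{-1}(B)$ has at most $\rho_{m-1}+1$ connected
components.
\end{enumerate}
\end{thm}

\begin{proof}
Taking preimages under a proper surjective morphism with connected fibers does
not change the number of connected components of a closed set. So, by Stein
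factorization, we may assume that $f$ is finite, of degree $r$ onto its image.
Set $z:=\dim Z$, and let $\fp$ be the ideal of $f(Z)$. Choose a finitely
generated graded $S/\fp$-module $F$ with $\tilde F\cong f_*\sO_Z$. It has rank
$r$, and
$$
M^j(F)=\Big(\bigoplus_aH^j\big(Z\setminus f^{-1}(B),\sO_Z(a)\big)\Big)^\vee .
$$

Suppose that $z\ge q$ and $f^{-1}(B)=\emptyset$. Then $M^z(F)=\Omega_Z$, which
has rank $r$ by \ref{top}(2). By Proposition~\ref{prop:restriction}, it also has
rank $r\rho_m$. But $U$ is not complete, so $\rho_m=0$ by \ref{top}(1). This
contradiction proves (1).

Now suppose that $z>q$, and let $B_1,\dots,B_k$ be the connected components of
$f^{-1}(B)$. Set
$$
\Omega_i:=\Big(\bigoplus_aH^z_{B_i}\big(Z,\sO_Z(a)\big)\Big)^\vee .
$$
Dualizing the long exact sequence of cohomology with supports in $f^{-1}(B)$, we
get an exact sequence of $S/\fp$-modules
$$
\Omega_Z\ \to\ \bigoplus_{i=1}^k\Omega_i\ \to\ M^{z-1}(F).
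$$
The variety $Z\setminus B_i$ is not complete, so
$H^z\big(Z\setminus B_i,\sO_Z(a)\big)=0$ by \ref{top}(1). Hence each component
$\Omega_Z\to\Omega_i$ of the first map is injective. It follows that the quotient
of $\Omega_Z^{\oplus k}$ by the diagonal embeds into $M^{z-1}(F)$. Since
$z-1\ge q$, Proposition~\ref{prop:restriction} gives
$$
(k-1)\,r\ \le\ \rank_{S/\fp}M^{z-1}(F)\ =\ r\,\rho_{m-1}.
$$
This proves (2).
\end{proof}

\section{Subvarieties with ample normal bundle}\label{section:ample}

Throughout this section, $X$, $Y$ and $\sN$ are as in
Assumptions~\ref{assumptions}. We fix an embedding $X\subset\p^N$, and write
$\sL$ for $\sO_X(1)$ and for all of its pullbacks.

\subsection{Cohomology of the complement}

When $X$ is smooth and $Y$ is a local complete intersection, the cohomology of
$X\setminus Y$ is finite dimensional in degrees $\ge q$ by work of Hartshorne
(\cite{Har68}, \cite[Chapter III]{Har70}). We need a quantitative version that
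survives restriction to singular subvarieties. As in \cite{Ott12}, we work on the
blowup of $Y$.

\begin{lemma}\label{lemma:vanishing}
Set $P:=\p_Y(\sN^*)$, and let $\sF$ be a coherent sheaf on $P$. There is a
positive integer $c$ such that
$$
H^j\big(P,\sF\otimes\sO_P(-s)\otimes\sL^{-a}\big)=0
\qquad\text{for all }j\ge q,\ a\ge1\text{ and }s\ge ca .
$$
\end{lemma}

\begin{proof}
For $s\ge q$, the only nonzero direct image of $\sO_P(-s)$ on $Y$ is the
$(q-1)$-st one. It is isomorphic to $\Sym^{s-q}\sN\otimes\det\sN$. So, setting
$P':=\p_Y(\sN)$, we have
$$
H^j\big(P,\sO_P(-s)\otimes\sL^{-b}\big)\cong
H^{j-q+1}\big(P',\sO_{P'}(s-q)\otimes\det\sN\otimes\sL^{-b}\big).
$$
The line bundle $\sO_{P'}(1)$ is ample. Choose $l\ge1$ such that
$\sO_{P'}(l)\otimes\sL^{-1}$ is nef. By Fujita's vanishing theorem
(\cite[Theorem 1.4.35]{Laz04}), there is an integer $s_0\ge0$ such that
$\sO_{P'}(s_0)\otimes\det\sN\otimes\sG$ has no higher cohomology for any nef line
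bundle $\sG$ on $P'$. Therefore
\begin{equation}\label{eq:vanishing}
H^j\big(P,\sO_P(-s)\otimes\sL^{-b}\big)=0
\qquad\text{for }j\ge q,\ b\ge0\text{ and }s\ge q+s_0+lb .
\end{equation}

Choose $v\ge1$ such that $\sA:=\sO_P(1)\otimes\sL^v$ is ample, and take a
resolution
$$
\cdots\ \to\ (\sA^{-t_1})^{\oplus r_1}\ \to\ (\sA^{-t_0})^{\oplus r_0}\ \to\
\sF\ \to\ 0
$$
with all $t_i\ge0$. The group in the statement vanishes provided that
$$
H^{j+i}\big(P,\sO_P(-s-t_i)\otimes\sL^{-a-vt_i}\big)=0
\qquad\text{for }0\le i\le\dim P .
$$
By \eqref{eq:vanishing}, this holds for $s\ge ca$, where
$c:=q+s_0+l+lv\max_{i\le\dim P}t_i$.
\end{proof}

\begin{prop}\label{prop:moderate}
Let $V\subset X$ be a subvariety not contained in $Y$. Then $U:=V\setminus Y$ is
$q$-moderate.
\end{prop}

\begin{proof}
Set $m:=\dim V$. Let $\tilde V$ be the blowup of $V$ along the ideal $\sI\sO_V$,
with exceptional Cartier divisor $E$ (possibly empty). Then
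$U\cong\tilde V\setminus E$, and
$$
H^j(U,\sL^{-a})=\varinjlim_sH^j\big(\tilde V,\sO_{\tilde V}(sE)\otimes\sL^{-a}\big).
$$
The surjection from $\Sym\sN^*$ onto the graded algebra associated to $\sI\sO_V$
embeds $E$ into $P=\p_Y(\sN^*)$, in such a way that
$\sO_E(E)\cong\sO_P(-1)_{|E}$. Let $c$ be the integer given by
Lemma~\ref{lemma:vanishing} for $\sF=\sO_E$. For $j\ge q$, $a\ge 1$ and $s>ca$,
the last term of the exact sequence
$$
H^j\big(\tilde V,\sO_{\tilde V}((s-1)E)\otimes\sL^{-a}\big)\to
H^j\big(\tilde V,\sO_{\tilde V}(sE)\otimes\sL^{-a}\big)\to
H^j\big(E,\sO_E(sE)\otimes\sL^{-a}\big)
$$
vanishes. Hence $H^j(U,\sL^{-a})$ is a quotient of $H^j(\tilde V,\sG^{a})$, where
$\sG:=\sO_{\tilde V}(cE)\otimes\sL^{-1}$. For any line bundle $\sG$ on a
projective variety of dimension $m$, one has $h^j(\sG^a)=O(a^m)$
(\cite[Section 1.2.B]{Laz04}).
\end{proof}

\subsection{Proof of Theorem~\ref{main_thm_null}}

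Let $\Sigma$ be the Zariski closure of $\Null(Y)$, and $V$ an irreducible
component of $\Sigma$. Every null subvariety lies in some component of $\Sigma$.
So the null subvarieties contained in $V$ are Zariski dense in $V$. In
particular, $\dim V\ge q$ and $V\not\subset Y$.

Suppose that $V$ meets $Y$. By Proposition~\ref{prop:moderate}, $V\setminus Y$ is
$q$-moderate. By Theorem~\ref{thm:criterion}(1), all null subvarieties contained
in $V$ lie in a closed subset $T\subsetneq V$. This contradicts their density.

So $V$ is disjoint from $Y$, and is itself null. Hence $\Sigma=\Null(Y)$.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:numerical}]
Take $\Sigma=\Null(Y)$. If $Z\subset\Sigma$, then $Z\cap Y=\emptyset$, and the
intersection number is zero. If $Z\not\subset\Sigma$, then $Z$ meets $Y$. We then
apply the positivity theorem of Fulton and Lazarsfeld (\cite{FL82}; see also
\cite[Chapter 8]{Laz04}). It says that the intersection class of a local complete
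intersection with ample normal bundle and a subvariety that meets it has positive
degree, whenever the expected dimension is nonnegative.
\end{proof}

The next example shows that the null locus is not detected by divisors, and that
the hypotheses are needed.

\begin{exmp}
Let $X=\p_{\p^q}\big(\sO_{\p^q}\oplus\sO_{\p^q}(1)^{\oplus2}\big)$. The
tautological line bundle defines a birational morphism onto the cone over
$\p^q\times\p^1$. Its exceptional locus is a section $\Sigma\cong\p^q$, which has
codimension $2$ and is mapped to the vertex. Let $Y$ be the preimage of a general
linear section of codimension $q$. Then $Y$ is a smooth surface with ample normal
bundle, and $\Null(Y)=\Sigma$.

For any $Y\subset X$ of codimension $q$, the general linear sections of $X$ of
dimension $q-1$ miss $Y$ and are dense. So the bound $\dim Z\ge q$ cannot be
lowered. The fibers of a morphism onto a curve show that ampleness of the normal
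bundle cannot be weakened to nefness.
\end{exmp}

\subsection{Proof of Theorem~\ref{main_thm_connected}}

For (1), we show that for every subvariety $V\subset X$ there is a bound that is
valid for all $f$ with $f(Z)\subset V$. We use induction on $\dim V$. There is
nothing to prove if $\dim V\le q$, if $V\subset Y$, or if $V\cap Y=\emptyset$.
Otherwise, Proposition~\ref{prop:moderate} and Theorem~\ref{thm:criterion}(2)
give a closed subset $T\subsetneq V$, and a bound for all $f$ with
$f(Z)\not\subset T$. Every other $f$ maps $Z$ into one of the finitely many
components of $T$, and the induction hypothesis applies.

\medskip

For (2), we apply Theorem~\ref{thm:criterion} to $V=X$ and $U=X\setminus Y$. Set
$m:=\dim X$, so that $m-1\ge q$. It remains to check that
$\rho_{m-1}+1\le\delta(Y)$.

Let $\hat X$ be the formal completion of $X$ along $Y$. We have
$H^m_Y\big(X,\sO_X(-a)\big)=\varinjlim_s\Ext^m\big(\sO_X/\sI^s,\sO_X(-a)\big)$.
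By Serre duality, the dual of this space is $H^0\big(\hat X,\omega_X(a)\big)$.
Set $\hat\Omega:=\bigoplus_aH^0\big(\hat X,\omega_X(a)\big)$. Dualizing the long
exact sequence of cohomology with supports in $Y$, and using \ref{top}(1), we
obtain an exact sequence
$$
0\ \to\ \Omega_X\ \to\ \hat\Omega\ \to\ M^{m-1}\ \to\
\bigoplus_aH^1\big(X,\omega_X(a)\big).
$$
The last module vanishes in large degrees, so it has rank $0$ over $S$. The
module $\Omega_X$ has rank $1$. Hence $\rho_{m-1}+1=\rank_S\hat\Omega$.

Set $\delta:=\delta(Y)$, and let $\sigma_0,\dots,\sigma_\delta\in\hat\Omega$ be
homogeneous elements, of degrees $a_0,\dots,a_\delta$. Fix a nonzero linear form
$x\in S$, an integer $b\ge\max_ia_i$, and a nonzero section
$\sigma\in H^0\big(X,\omega_X(b)\big)$; the latter exists if $b$ is large. The
$\delta+1$ formal rational functions $x^{b-a_i}\sigma_i/\sigma$ are linearly
dependent over $K(X)$. Clearing denominators gives a nontrivial $S$-linear
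relation among the $\sigma_i$. Since $\hat\Omega$ is generated by homogeneous
elements, we conclude that $\rank_S\hat\Omega\le\delta$.
\qed

\begin{rem}
In the setting of Theorem~\ref{main_thm_connected}(2), suppose that $Z$ is normal,
and that $f(Z)\not\subset T$ has dimension $>q$. Let $B$ be a connected component
of $f^{-1}(Y)$. Every connected \'etale Galois cover of $Z$ is irreducible, so
the preimage of $B$ in it has at most $\delta(Y)$ components. Hence the image of
$\pi_1^{\text{\'et}}(B)$ in $\pi_1^{\text{\'et}}(Z)$ has index at most
$\delta(Y)$. For $Z=X$ and $Y$ smooth, the finiteness of this index is known even
for topological fundamental groups (\cite{NR98}).
\end{rem}

\end{document}
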